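\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}
\renewcommand{\d}{\partial}\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}\newcommand{\K}{\mathbf K}
\newcommand{\calP}{\mathcal P}\newcommand{\calM}{\mathcal M}
\newcommand{\calG}{\mathcal G}\newcommand{\calB}{\mathcal B}
\newcommand{\inn}{\mathrm{in}}\newcommand{\fa}{\mathfrak a}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}\newcommand{\fluct}{\operatorname{fluct}}

\begin{document}
\title{Free energy in the random normal matrix model with singular droplets}
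\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We expand the free energy of the planar determinantal Coulomb gas, up to a vanishing error, for every potential which is real-analytic and strictly subharmonic near its droplet $S$ and has no outposts. No symmetry is required, $S$ may have any topology, and its boundary may have cusps and double points. The expansion reads
\[\log Z_n=C_1n^2+C_2n\log n+C_3n+C_4\log n+\calG_n+O(n^{-c}),\]
where $\calG_n$ is quasi-periodic in $n$, and is constant if $S$ is connected. We find
\[C_4=\frac{6-\chi(S)}{12}+\sum_{\text{cusps}}\frac{q-1}{24(q+2)},\]
where $(2,q)$ is the type of the cusp. Thus the topological law of Jancovici, Manificat and Pisani holds precisely when there are no cusps. The proof rests on a hierarchy of Ward identities and needs no local parametrix at the singular points.
\end{abstract}
\maketitle

\section{Introduction}

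\subsection{Potential-theoretic setup}
We begin by fixing notation; the potential theory can be found in \cite{ST}. Put $dA=dx\,dy/\pi$ and $\Delta=\d\dbar$. Let $Q:\C\to\R\cup\{+\infty\}$ be lower semicontinuous and finite on some open set, with $\liminf_{z\to\infty}Q(z)/\log|z|>2$. The \emph{equilibrium measure} $\sigma$ is the probability measure minimizing
\[I_Q[\mu]=\iint\log\frac1{|z-w|}\,d\mu(z)\,d\mu(w)+\int Q\,d\mu ,\]
and its support $S$ is the \emph{droplet}. The \emph{obstacle function} is
$\check Q(z)=\int\log|z-w|^2d\sigma(w)+\mathrm{const}$, normalized so that $\check Q=Q$ on $S$. We assume throughout:
\begin{itemize}
\item[(i)] $Q$ is $C^\infty$ and $\rho:=\Delta Q>0$ in a neighbourhood of $S$, so that $d\s_{}\!\!\igma=\rho\mathbf 1_S\,dA$;
\item[(ii)] $Q$ is real-analytic in a neighbourhood of $\d S$;
\item[(iii)] there are no outposts, i.e., $Q>\check Q$ off $S$.
\end{itemize}

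No regularity of $\d S$ is assumed. By Sakai's theorem \cite{Sa1} (see \cite{AKMW} for its application to droplets), $\d S$ consists of finitely many analytic arcs and finitely many \emph{singular points}. In suitable Euclidean coordinates centred at a singular point, $S$ is locally the region between two graphs $y=f_\pm(x)$, and there are two possibilities.
\begin{itemize}
\item \emph{Double point}: the graphs lie over an interval around $0$, and $f_+-f_-\asymp x^{2k}$ for some $k\ge1$.
\item \emph{Cusp of type $(2,q)$}: the graphs lie over $x\ge0$, and $f_+-f_-\asymp x^{q/2}$ with $q$ odd.
\end{itemize}
The types that occur are $q=5,9,13,\ldots$; see \cite{Sa2}, and \cite{AKMW} for examples of droplets with cusps.

\subsection{Coulomb gas ensembles}
The partition function is
\[Z_n=\int_{\C^n}\prod_{i<j}|z_i-z_j|^2\prod_{j=1}^ne^{-nQ(z_j)}\,dA(z_j).\]
We write $\E_n$ for expectation with respect to the corresponding Gibbs measure, and $\fluct_nh=\sum_jh(z_j)-n\int h\,d\sigma$.

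\subsubsection{Geometric functionals} Besides the energy $I_Q[\sigma]$, we need the following quantities.
\begin{itemize}
\item[(I)] The negative entropy $E_Q[\sigma]=\int\log\rho\,d\sigma$.
\item[(II)] The connected components $S^0,\ldots,S^g$ of $S$, and the Euler characteristic $\chi(S)$, which is $g+1$ minus the number of bounded components of $\C\setminus S$.
\item[(III)] The components $O_1,\ldots,O_m$ of the interior of $S$ and their masses $M_\nu=\sigma(O_\nu)$. We fix points $b_\nu\in O_\nu$ and put $\ell_\nu(z)=\log|z-b_\nu|^2$.
\item[(IV)] The \emph{anomaly}
\begin{equation}\label{anom}
\fa(S)=\frac{\chi(S)}{12}-\sum_p\frac{q_p-1}{24(q_p+2)},
\end{equation}
where $p$ runs over the cusps and $(2,q_p)$ is the type of $p$.
\end{itemize}

\subsection{The free energy} The main result is as follows.

\begin{thm}\label{main}
Assume {\rm(i)--(iii)}. There are $c>0$ and a continuous function $\calG$ on the torus $(\R/\Z)^g$ such that, as $n\to\infty$,
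\begin{align*}
\log Z_n={}&-n^2I_Q[\sigma]+\frac12n\log n+n\Big[\frac{\log2\pi}2-1-\frac{E_Q[\sigma]}2\Big]\\
&+\Big[\frac{6-\chi(S)}{12}+\sum_p\frac{q_p-1}{24(q_p+2)}\Big]\log n+\calG_n+O(n^{-c}),
\end{align*}
where $\calG_n=\calG\big(n\sigma(S^1),\ldots,n\sigma(S^g)\big)$. In particular, $\calG_n$ is a constant if $S$ is connected.
\end{thm}

\begin{cor}
The coefficient of $\log n$ equals $(6-\chi(S))/12$ if and only if $\d S$ has no cusps. Double points do not affect it, while each cusp of type $(2,5)$ increases it by $1/42$.
\end{cor}

\begin{rem}
The proof expresses the differential of $\calG$ through a Szeg\H o kernel, see \eqref{dG}. It does not evaluate the remaining additive constant.
\end{rem}

\subsubsection{Fluctuations} The anomaly is also visible in the mean of a suitable linear statistic. Put $\kappa=\rho^{-1}\Delta\log\rho$.

\begin{thm}\label{fl}
Let $h$ be real, bounded, smooth near $S$, and equal to $Q-\sum_\nu M_\nu\ell_\nu$ near $\d S$. Then, for some $c>0$,
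\[\E_n\fluct_nh=\frac12\int_S\log\rho\;\Delta h\,dA+\frac1n\Big[\fa(S)+\frac16\int_S\kappa\,(\Delta h-\rho)\,dA\Big]+O(n^{-1-c}).\]
\end{thm}

\subsection{Comments and related work}
The terms of order $n$ and larger are known for regular droplets, also at other temperatures \cite{LS,BBNY}. The coefficient $(6-\chi)/12$ was predicted by Jancovici, Manificat and Pisani \cite{JMP}, and the constant term by Zabrodin and Wiegmann \cite{ZW}. For radial potentials these predictions were proved by Byun, Kang and Seo \cite{BKS}. Ameur, Charlier and Cronvall \cite{ACC} extended that work to droplets with spectral gaps and found the oscillatory term $\calG_n$. Their expansion is the starting point of the present paper. Beyond radial symmetry, the predictions have been confirmed for quadratic potentials with a point charge \cite{BSY,BYY}.

Much less is known for singular droplets. The expansion in \cite{BSY} covers one droplet with a double point. There $\chi(S)=0$ and the coefficient of $\log n$ is $1/2$, in agreement with Theorem \ref{main}. Local statistics near singular points are studied in \cite{AKMW,KLY}. To our knowledge, the coefficient of $\log n$ has not been found before for any droplet with a cusp. Logarithmic anomalies of other origins are produced by zeros of $\Delta Q$ \cite{B} and by corners of a hard wall \cite{JV}. For singular edges in dimension one, see \cite{DDL}.

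The following heuristic check is not used in the proof. If the exterior conformal map has a critical point at distance $\delta$ from the circle, the constant term of \cite{ZW} behaves like $-\frac1{24}\log\delta$. The KdV scaling proposed for cusps in \cite{TWZ} stops this divergence at $\delta\approx n^{-(q-1)/(q+2)}$, which gives the value in Theorem \ref{main}.

Our method is to make $n$ continuous by inserting charges at the points $b_\nu$. The derivative of the free energy is then the mean of a statistic as in Theorem \ref{fl}. Ward identities turn this mean into a contour integral, in which the contribution of the unknown local behaviour at the singular points cancels by Cauchy's theorem. Each cusp leaves only a simple pole, with an explicit residue.

Several ingredients are adapted from earlier work. The use of Ward identities follows \cite{ZW,AHM}, and the identities in Lemma \ref{ward} extend them to higher order. The kernel $\Lambda$ below is related to the $\dbar$-problem of Its and Takhtajan \cite{IT}. The proof of Lemma \ref{ext} combines Widom's extremal problems \cite{W} with the quasi-polynomials and error function cutoffs of \cite{HW,He}. The number $1/16$ in \eqref{l2} is the dimension of a twist field, familiar from the Virasoro constraints of matrix models \cite{DVV}.

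\subsection{Plan of this paper}
Section \ref{s2} introduces the interpolating ensembles and the Ward identities. Section \ref{s3} gives asymptotics inside and outside the droplet. In Section \ref{s4} we derive a trace formula and prove Theorem \ref{fl}. Theorem \ref{main} is proved in Section \ref{s5}.

\section{Preliminaries}\label{s2}

\subsection{The boundary of the droplet}
Write $U=\hat\C\setminus S$, $d(z)=\dist(z,\d S)$ and $\xi=\d Q$. We orient $\d S$ with $S$ to the left, and call an arc of $\d S$ \emph{regular} if it contains no singular point. Fix a small compact neighbourhood $\Omega$ of $S$.

By Sakai's theorem and reflection, there is a conformal bijection $\psi:D\to U$ which is meromorphic near $\bar D$. Here $D$ is a finite union of bounded circle domains with disjoint closures. We write $z=\psi(\zeta)$, and let $\Sigma\subset\d D$ be the preimage of the singular points. The zeros of $\psi'$ on $\d D$ are simple and lie over the cusps.

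Let $V$ be the multivalued holomorphic function on $U\setminus\{\infty\}$ with $2\re V=\check Q$. Since $V'=\xi$ on $\d S$, the function $V\circ\psi$ continues analytically across $\d D$. In $\Omega\setminus S$, and by continuation on both sides of the regular arcs, we put
\[R=Q-2\re V,\qquad\eta=\d R=\xi-V'.\]
Let $y$ be the signed distance to $\d D$, positive in $D$. Then
\begin{equation}\label{R}
R\circ\psi=y^2\big(2\rho|\psi'|^2+O(y)\big),\qquad R\ge cy^C\ge c'd^{\,C}\quad\text{on }\Omega\setminus S.
\end{equation}
The second estimate is \L ojasiewicz's inequality together with (iii).

Near a singular point $p$, the function $V'$ has two branches $\xi_\pm$. They are obtained by substituting the Schwarz functions of the two arcs for $\bar z$ in $\d Q$. Since $\dbar\xi=\rho\ne0$, the difference $\xi_+-\xi_-$ vanishes to the same order as the width of $S$. At a double point, $\xi_\pm$ are holomorphic. At a cusp they are the two values of a holomorphic function of $(z-p)^{1/2}$, and $\xi_+-\xi_-\sim\mathrm{const}\cdot(z-p)^{q/2}$. In both cases
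\[Y(z,\xi)=(\xi-\xi_+(z))(\xi-\xi_-(z))\]
has holomorphic coefficients, and $Y(z,\d Q(z))$ vanishes on $\d S$.

\subsection{Ensembles with point charges}
Let $\lambda$ be large and $\eps=1/\lambda$. Let $t\in[0,1]^m$ be such that $N=\lambda-\sum t_\nu$ is an integer. We consider the gas of $N$ particles in $\Omega$ with weight $e^{-\phi}$, where
\[\phi=\lambda Q-\sum_\nu t_\nu\ell_\nu .\]
Let $\calP$ be the space of polynomials of degree less than $N$, with the norm of $L^2(\Omega,e^{-\phi}dA)$. Denote its reproducing kernel by $K$ and the orthogonal projection onto it by $\mathsf P$. The one-point function is $\K(z)=K(z,z)e^{-\phi(z)}\mathbf 1_\Omega(z)$. Put
\[\Pi=\prod_\nu(z-b_\nu)^{t_\nu},\qquad E=e^{\lambda V}/\Pi,\qquad x_\nu=\lambda M_\nu-t_\nu\mod1 .\]
Then $|E|^2e^{-\phi}=e^{-\lambda R}$ and $|E|\asymp|z|^N$ at infinity. The function $E$ is multivalued in $U$. Its multipliers are unimodular, and they depend only on the sums of the $x_\nu$ over the connected components of $S$.

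All estimates below are uniform in $t$. The letters $c,C$ denote positive constants which may change from line to line.

Choose smooth functions $\ell_\nu^*\ge\ell_\nu$, equal to $\ell_\nu$ outside very small discs about $b_\nu$. For large $\lambda$, the function $\varphi=\lambda\check Q-\sum t_\nu\ell^*_\nu$ is subharmonic, and $\varphi\le\phi$.

\begin{lem}\label{basic}
Let $f\in\calP$.
\begin{itemize}
\item[(a)] $|f|^2e^{-\phi}\le C\lambda^2\|f\|^2e^{-\lambda(Q-\check Q)}$ on $\Omega$.
\item[(b)] $|f(z)|\le C\lambda^{1/4}d(z)^{-C}|E(z)|\,\|f\|$ for $z\in\Omega\setminus S$ with $d(z)\ge\lambda^{-1/4}$.
\item[(c)] If $v$ is bounded and supported in $\Omega$, then $\dbar u=v$ has a solution with $u=O(|z|^{N-1})$ at infinity and
$\int|u|^2e^{-\varphi}(1+|z|^2)^{-1}dA\le C\int|v|^2e^{-\varphi}dA$.
\end{itemize}
\end{lem}

\begin{proof}
Apply the sub-mean inequality on circles of radius $\asymp\lambda^{-1/2}$ which stay at distance $\gtrsim\lambda^{-1/2}$ from the $b_\nu$. This gives $|f|^2e^{-\lambda Q}\le C\lambda^2\|f\|^2$ on $S$. The maximum principle for $|f/E|$ in $U$ then gives (a).

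For (b), let $u$ be $(f/E)\circ\psi$ multiplied by the monic polynomial whose zeros are those of $\psi'$ on $\d D$. Since $\lambda R\le C$ for $0<y<\lambda^{-1/2}$, the integral of $|u|^2$ over this strip is at most $C\|f\|^2$. Hence its integral over some level set $y=y_0<\lambda^{-1/2}$ is at most $C\lambda^{1/2}\|f\|^2$. As $|u|^2$ is subharmonic in $D$, (b) follows.

Part (c) is H\"ormander's estimate \cite[Theorem 4.2.1]{Ho}.
\end{proof}

For $t=0$ and $\lambda=n$, the bound (a) holds on all of $\C$. So the Gram matrices of $\calP$ over $\C$ and over $\Omega$ agree up to a factor $1+O(e^{-cn})$. It is therefore enough to prove both theorems for the gas confined to $\Omega$.

\subsection{A hierarchy of Ward identities}
Define
\[\Lambda(z,w)=\frac1{z-w}-\int_\Omega\frac{K(z,u)}{u-w}\,e^{-\phi(u)}dA(u).\]
Thus $\Lambda(\cdot,w)$ is the unique element of $\frac1{z-w}+\calP$ which is orthogonal to $\calP$. For $w\ne b_1,\ldots,b_m$, define $m_j(w)$ by
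\[\calM(s,w)=s\,\Lambda(w+s,w)\frac{\Pi(w+s)}{\Pi(w)}=\sum_{j\ge0}m_j(w)\frac{s^j}{j!},\qquad m_0=1 .\]

\begin{lem}\label{ward}
Away from the points $b_\nu$ we have $|m_j|\le\lambda^{C_j}$ and
\begin{equation}\label{hier}
\dbar m_{j+1}=(j+1)(\d+\lambda\xi)^j\K\quad\text{in the interior of }\Omega,\qquad j\ge0 .
\end{equation}
Moreover, $m_1(w)=\int\frac{\K(u)}{w-u}dA(u)+\sum_\nu\frac{t_\nu}{w-b_\nu}$.
\end{lem}

\begin{proof}
The function $\Lambda-\frac1{z-w}$ is holomorphic in $z$, and its $\dbar_w$-derivative is $K(z,w)e^{-\phi(w)}$. Hence
\[\dbar_w\calM=s\,e^{-\lambda Q(w)}\,\Pi(w+s)K(w+s,w)\overline{\Pi(w)}.\]
The kernel $\Pi(z)K(z,w)\overline{\Pi(w)}$ is holomorphic in $z$ and $\bar w$, and equals $e^{\lambda Q}\K$ on the diagonal. This gives \eqref{hier}.

Next, $(z-w)\Lambda(z,w)=\E\prod_j\frac{z-z_j}{w-z_j}$. Indeed, the right side is a polynomial of degree $N$ with value $1$ at $w$. Its quotient by $z-w$ is orthogonal to $\calP$, as one sees by antisymmetrizing in $z,z_1,\ldots,z_N$. This gives the formula for $m_1$. It also gives the bound on $m_j$, by Lemma \ref{basic}(a) and Hadamard's inequality for the correlation functions.
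\end{proof}

\section{Asymptotics on the two sides of the boundary}\label{s3}

\subsection{Inside the droplet}
For a smooth function $f$, write $f^\sharp$ for the formal series $\sum_k\d^kf\,s^k/k!$. Define formal series in $s$ by
\[\calM=e^{\lambda(Q^\sharp-Q)}\mu,\qquad\mu=\sum_k\mu_ks^k,\qquad\varpi=\sum_k\frac{\d^k\rho}{(k+1)!}s^k.\]
Then \eqref{hier} says that $\lambda s\varpi\mu+\dbar\mu=s\K^\sharp$. The coefficient of $s$ gives $\K=\lambda\rho+\dbar\mu_1$. So \eqref{hier} is equivalent to
\begin{equation}\label{rec}
\mu=\frac{\rho^\sharp}{\varpi}+\eps\mathcal L\mu,\qquad\mathcal L\mu=\frac1\varpi\Big[(\dbar\mu_1)^\sharp-\frac{\dbar\mu}s\Big].
\end{equation}
Let $\mu^\inn=\sum_i\eps^i\mathcal L^i(\rho^\sharp/\varpi)$ be the formal solution, and let $m_j^\inn$ and $\K^\inn=\dbar m_1^\inn$ be the corresponding formal series in $\eps$. They satisfy \eqref{hier} and do not depend on $t$. Their coefficients are smooth on $\Omega$ and real-analytic near $\d S$. In estimates we truncate them at order $\eps^2$.

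With $J=\d\log\rho$, we have
$\rho^\sharp/\varpi=1+\frac12Js+(\frac13\d J+\frac1{12}J^2)s^2+\cdots$. The coefficient of $s$ in $\mathcal L(\rho^\sharp/\varpi)$ is therefore $\frac16\d\kappa$, and we obtain the familiar bulk expansion
\begin{equation}\label{m1}
m_1^\inn=\lambda\xi+\tfrac12J+\tfrac\eps6\d\kappa+\cdots,\qquad
\K^\inn=\lambda\rho+\tfrac12\Delta\log\rho+\tfrac\eps6\Delta\kappa+\cdots.
\end{equation}

\begin{lem}\label{int}
Fix $j$. Let $a$ be smooth and $O(d^k)$, with $k$ sufficiently large. Unless $t=0$, assume also that $a$ vanishes near the $b_\nu$. Then
\[\int_Sa\,(m_j-m_j^\inn)\,dA=O(\eps^2),\qquad\int_Sa\,(\K-\K^\inn)\,dA=O(\eps^2).\]
\end{lem}

\begin{proof}
By Lemmas \ref{basic}(a) and \ref{ward}, the zone $d\le2\lambda^{-1/4}$ contributes $O(\eps^2)$ if $k$ is large. So we may replace $a$ by a function supported where $d\ge\lambda^{-1/4}$, whose derivatives of order $i$ are $O(\lambda^{i/4})$.

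Let $w\in S$ lie in this support. Cut off the function
\[\Pi(z)^{-1}\exp\lambda\big[\d Q(w)(z-w)+\tfrac12\d^2Q(w)(z-w)^2\big]\]
at distance $\frac12\lambda^{-1/4}$ from $w$, and correct it by Lemma \ref{basic}(c). After normalization we get $f\in\calP$ with $f(w)=1$ and $\|f\|\le Ce^{-\phi(w)/2}$. Since
\[\Lambda(\cdot,w)=\frac f{\cdot-w}-\mathsf P\frac f{\cdot-w},\]
Lemma \ref{basic}(a) gives $|\calM(s,w)e^{-\lambda\xi(w)s}|\le\lambda^C$ for $|s|\le\lambda^{-1/2}$. By Cauchy's estimates,
\[\mu_l(w)=O(\lambda^{C+l/2}),\]
where the exponent $C$ does not depend on $l$.

Now iterate \eqref{rec} $i$ times. The remainder is $\eps^i\mathcal L^i\mu$. The coefficient of $s^r$ in $\mathcal L^i\mu$ is a combination, with smooth coefficients, of derivatives of the $\mu_l$, $l\le r+i$, of order at most $r+2i-l$. Moving these derivatives onto the test function, we bound the remainder by $O(\lambda^{C+r/2-i/4})$. This proves the first assertion, as $i$ is arbitrary. The second follows in the same way from $\K=\dbar m_1$.
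\end{proof}

\subsection{Outside the droplet}
We use the Szeg\H o kernel with multipliers; see \cite{W} and \cite[Chapter VI]{Fa}. For $w\in U$ there are multivalued functions $L(\cdot,w)$ and $L^*(\cdot,w)$ on $U$ with the following properties.
\begin{itemize}
\item Both vanish at infinity and on the components of $U$ not containing $w$. The functions $EL$ and $L^*/E$ are single-valued.
\item $L^*$ is holomorphic. $L$ is holomorphic except for a simple pole at $w$, with residue $1$ on a chosen branch.
\item On $\d S$,
\begin{equation}\label{bd}
\overline L\,\rho^{-1/2}|dz|=-iL^*dz .
\end{equation}
\item The kernel $L(\psi(\zeta_1),\psi(\zeta_2))\sqrt{\psi'(\zeta_1)\psi'(\zeta_2)}$ continues analytically to a neighbourhood of $\bar D\times\bar D$. Its only singularity is $1/(\zeta_1-\zeta_2)$.
\end{itemize}
To recall the reason, \eqref{bd} glues half-differentials into a line bundle on the Schottky double of each component of $D$, of degree one less than the genus. A holomorphic section $(u,u^*)$ would satisfy $\int|u|^2\rho^{-1/2}|dz|=-i\oint uu^*dz=0$. So the bundle has no sections, and $L$ is its Cauchy kernel. It depends on $\lambda$ and $t$ only through the multipliers, and does so continuously. All bounds are therefore uniform.

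Write $sL(w+s,w)=\sum_jl_j(w)s^j/j!$. Regarding $\zeta$ as a function of $z$, we have
\[l_1=B_1\zeta',\qquad l_2=\tfrac16\{\zeta,z\}+B_1\zeta''+B_2\zeta'^2,\]
where $B_1,B_2$ are holomorphic on $\bar D$ and $\{\zeta,z\}$ is the Schwarzian derivative. Thus $l_1dz$ is a holomorphic form on $\bar D$, and $l_2$ is regular at double points. At a cusp $p$,
\begin{equation}\label{l2}
l_2=\frac1{16(z-p)^2}+O(|z-p|^{-3/2}).
\end{equation}

Define $\tilde m_j$ by
\begin{equation}\label{tilde}
\sum_j\tilde m_j\frac{s^j}{j!}=e^{-\lambda(V(w+s)-V(w))}\calM(s,w)=s\,\Lambda(w+s,w)\frac{E(w)}{E(w+s)} .
\end{equation}
Near regular arcs, define $\tilde m_j^\inn$ from $m^\inn_j$ in the same way.

\begin{lem}\label{ext}
There is $c>0$ such that, for each $j$ and all $w\in\Omega\setminus S$ with $d(w)\ge\lambda^{-c}$,
\[\tilde m_j(w)=l_j(w)+O\big(\lambda^{-c}d(w)^{-C_j}\big).\]
\end{lem}

\begin{proof}
The idea is to use a trial function which is damped at the singular points. Let $r=\lambda^{-a}$ and
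\[\gamma(\zeta)=\prod_{\zeta_0\in\Sigma}\Big(\frac{\zeta-\zeta_0}{\zeta-\zeta_0-r^{1/2}n_0}\Big)^k,\]
where $n_0$ is the outer unit normal of $D$ at $\zeta_0$. Then $\|\gamma-1\|^2_{L^2(\d D)}=O(r^{1/2})$. We choose the constants in the following order.
\begin{itemize}
\item Take $A$ so large that $\psi$ is injective on
\[D_r=\{\dist(\zeta,D)<r^A,\ \dist(\zeta,\Sigma)>r\}\]
and $R\asymp|\psi'|^2y^2$ on the collar $\mathcal C=D_r\cap\{|y|<r^A\}$. This is possible by \eqref{R}, because the arcs at a singular point have finite order of contact.
\item Take $a>0$ so small that $\lambda R\ge\lambda^{1/2}$ on the part of $D_r\cap\psi^{-1}(\Omega)$ where $|y|\ge r^A/2$, and so that the factors $r^{-C}$ below are at most $\lambda^{1/10}$.
\item Take $k$ so large that $|\gamma|\le\lambda^{-100}$ within distance $2r$ of $\Sigma$.
\end{itemize}
Let $d=d(w)\ge\lambda^{-c}$ with $c$ much smaller than $a$. Then $L=L(\cdot,w)$ and $L^*$, multiplied by $\sqrt{\psi'}$, are holomorphic and $O(d^{-C})$ in a collar of $\d D$ much wider than $\mathcal C$. We identify $D_r$ with its image under $\psi$.

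Let $\tau$ be a cutoff supported in $D_r$, equal to $1$ where $\dist(\zeta,D)\le r^A/2$ and $\dist(\zeta,\Sigma)\ge2r$. Put $f_0=\tau\gamma EL$. Away from its pole, $f_0$ satisfies $\int|\dbar f_0|^2e^{-\varphi}dA=O(\lambda^{-20})$. Subtracting the solution $u$ from Lemma \ref{basic}(c), we obtain
\[f=f_0-u\in\gamma(w)E(w)\Big(\frac1{z-w}+\calP\Big).\]

We claim that $f$ is almost orthogonal to $\calP$. Let $f_1\in\calP$ with $\|f_1\|=1$. Lemma \ref{basic}(a) gives
\begin{equation}\label{ip}
\langle f_1,f\rangle=\int_{\mathcal C}\frac{f_1}E\,\tau\,\overline{\gamma L}\,e^{-\lambda R}dA+O(\lambda^{-5}).
\end{equation}
On $\mathcal C$, let $\hat R=\pm\sqrt R$ have the sign of $y$, and put $\Psi=\int_{-\infty}^{\hat R}e^{-\lambda v^2}dv$. Changing $\Psi$ by an exponentially small amount, we make it constant for $y\ge\frac34r^A$, and we extend it to $D_r$ by that constant. The function $f_1\gamma L^*/E$ is single-valued, holomorphic on $D_r$, and $O(z^{-2})$ at infinity. Its integral against $\dbar(\tau\Psi)$ is therefore zero. The term containing $\dbar\tau$ is negligible, since there either $\gamma$ is small, or $\Psi\le e^{-\lambda R}$ and $\lambda R\ge\lambda^{1/2}$. Hence
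\[\int_{\mathcal C}\frac{f_1}E\,\tau\gamma L^*\,\dbar\hat R\;e^{-\lambda R}dA=O(\lambda^{-5}).\]
On $\d S$ we have $\sqrt2\,\dbar\hat R=-i\rho^{1/2}dz/|dz|$, so \eqref{bd} gives $\sqrt2L^*\dbar\hat R=\overline L$. Subtract $\sqrt2$ times the last integral from \eqref{ip}. The resulting amplitude is $(\bar\gamma-\gamma)\overline L$ on $\d S$, and it varies by $O(|y|r^{-C})$ off $\d S$. By the Cauchy--Schwarz inequality,
\[|\langle f_1,f\rangle|^2\le C\lambda^{-1/2}\Big(\int_{\d S}|\gamma-\bar\gamma|^2|L|^2|dz|+\frac{r^{-C}}\lambda\Big)\le C\lambda^{-1/2}r^{1/2}d^{-C}.\]

Thus $\|\mathsf Pf\|\le C\lambda^{-1/4}r^{1/4}d^{-C}$, and $\gamma(w)E(w)\Lambda(\cdot,w)=f-\mathsf Pf$. We estimate $\mathsf Pf$ by Lemma \ref{basic}(b) and $u$ by the mean value inequality. On a circle $|z-w|=d/2$, this gives
\[\Lambda(z,w)E(w)/E(z)=L(z,w)+O(r^{1/4}d^{-C}).\]
(The proof of Lemma \ref{basic}(b) also applies if this circle leaves $\Omega$.) Cauchy's estimates finish the proof.
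\end{proof}

\section{A trace formula}\label{s4}

\subsection{Division of test functions}
Let $\mathcal F$ be the class of smooth functions on $\Omega$ which are real-analytic near the singular points. Let $\mathcal A$ consist of those $a\in\mathcal F$ which are supported near $\d S$, are holomorphic near the singular points, and have $\dbar a$ vanishing to infinite order on $\d S$. By Borel's lemma, every smooth function with compact support in a regular arc extends to an element of $\mathcal A$.

\begin{lem}\label{div}
Given $F\in\mathcal F$ and $k\ge1$, there are $a_j\in\mathcal A$ and $F_1\in\mathcal F$, depending polynomially on $\eps$, such that
\begin{equation}\label{rep}
F=\sum_{j<2k}(\xi-\eps\d)^ja_j+F_1+O(\eps^3),\qquad F_1=O(d^k).
\end{equation}
\end{lem}

\begin{proof}
It suffices to write $F=\sum_{j<2k}a_j\xi^j+O(d^k)$. The terms containing $\eps$ then belong to $\mathcal F$ and can be removed order by order.

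Since $\dbar\xi\ne0$, near a singular point $F$ is a holomorphic function of $(z,\xi)$. Weierstrass division by $Y^k$ gives the representation there. After subtracting it with a cutoff from $\mathcal A$, we may assume that $F$ vanishes near the singular points.

Along the regular arcs, $\eta$ is a defining function times a nonvanishing factor. Subtract from $F$ an extension in $\mathcal A$ of its boundary values, divide by $\eta$, and repeat. This expands $F$ in powers of $\eta=\xi-V'$, and hence in powers of $\xi$.
\end{proof}

\subsection{The boundary form}
Given \eqref{rep}, let $A=\sum\eps^ja_j\d^j$. In $U$ and near the regular arcs, define $\tilde a_j$ by $e^{-\lambda V}Ae^{\lambda V}=\sum\eps^j\tilde a_j\d^j$. Transposing, we get
\begin{equation}\label{rep2}
\sum_j(\xi-\eps\d)^ja_j=\sum_j(\eta-\eps\d)^j\tilde a_j .
\end{equation}
We write $\tilde a_j=\sum_i\eps^i\tilde a_{j,i}$. Applying $A$ in the variable $z=w+s$ to $(\calM-1)/s$, at $s=0$, gives
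\begin{equation}\label{gauge}
\sum_j\frac{\eps^j}{j+1}a_jm_{j+1}=\sum_j\frac{\eps^j}{j+1}\tilde a_j\tilde m_{j+1}+\mathsf c,
\end{equation}
where $\mathsf c$ is the value of the left side for $\calM=e^{\lambda(V(w+s)-V(w))}$. The same identity holds for $m^\inn$. It also holds with $\dbar a_j,\dbar\tilde a_j,\dbar\mathsf c$ in place of $a_j,\tilde a_j,\mathsf c$.

Integration by parts produces the Lagrange concomitant
\[\calB=\eps\sum_j\sum_{i<j}(\xi-\eps\d)^ia_j\cdot(\xi+\eps\d)^{j-1-i}\K^\inn,\]
which satisfies
\begin{equation}\label{lag}
\sum_ja_j(\xi+\eps\d)^j\K^\inn=\K^\inn\sum_j(\xi-\eps\d)^ja_j+\d\calB .
\end{equation}
Identity \eqref{lag} holds for any function in place of $\K^\inn$, and this determines $\calB$ as a differential expression. So $\calB$ is unchanged when $(\xi,a_j)$ is replaced by $(\eta,\tilde a_j)$.

On the regular arcs we define
\begin{equation}\label{om}
\omega=\sum_j\frac{\eps^j}{j+1}\tilde a_j\,(l_{j+1}-\tilde m^\inn_{j+1})\,dz-\calB\,d\bar z .
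\end{equation}
Since $\eta=0$ there, $\tilde m_j^\inn=O(\lambda^{\lfloor j/2\rfloor})$, and the terms of \eqref{om} which contain $\tilde a_j$ are $O(\eps^{\lfloor j/2\rfloor})$. Hence
\[\omega=\omega_0[F]+\eps\,\omega_1[F]+O(\eps^2),\]
and only $\tilde a_{0,0},\ldots,\tilde a_{3,0},\tilde a_{0,1},\tilde a_{1,1}$ enter into $\omega_0$ and $\omega_1$. By \eqref{rep2}, these coefficients are determined recursively by the derivatives of $F$ on the arc. For example, $\tilde a_{0,0}=F$ and $\tilde a_{1,0}=\dbar F/\rho$. So $\omega_0$ and $\omega_1$ are linear differential operators in $F$, and they can be applied to any function which is smooth near a regular arc. In the variable $\zeta$, their coefficients are meromorphic near $\d D$, with poles only on $\Sigma$.

From now on, $\oint$ means integration over $\d S$, with small indentations into $U$ around the singular points.

\begin{prop}\label{trace}
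Let $F\in\mathcal F$ vanish near the $b_\nu$ (this is not needed if $t=0$). Then
\[\int F\K\,dA=\int_SF\K^\inn dA+\frac1{2\pi i}\oint\big(\omega_0[F]+\eps\,\omega_1[F]\big)+O(\lambda^{-c}).\]
If $F|_{\d S}$ is the boundary value of a bounded holomorphic function $\mathsf g$ on $U$, then the error is $O(\lambda^{-1-c})$.
\end{prop}

\begin{proof}
Take $k$ large in \eqref{rep}. By \eqref{hier} and integration by parts,
\[\int F\K\,dA=\int F_1\K\,dA-\sum_j\frac{\eps^j}{j+1}\int\dbar a_j\;m_{j+1}\,dA+O(\eps^2).\]
We split the integrals over $S$ and $U$.

On $S$, Lemma \ref{int} lets us replace $\K,m_j$ by $\K^\inn,m_j^\inn$. By Green's formula, \eqref{hier} and \eqref{lag}, the contribution of $S$ is
\begin{equation}\label{inpart}
\int_SF\K^\inn dA-\frac1{2\pi i}\oint\Big(\sum_j\frac{\eps^j}{j+1}a_jm^\inn_{j+1}dz+\calB\,d\bar z\Big)+O(\eps^2).
\end{equation}
The form integrated here is holomorphic in $\zeta$ near $\Sigma$, so the indentations are harmless.

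On $U$, the integral of $F_1\K$ is $O(\eps^2)$, by Lemma \ref{basic}(a) and \eqref{R}. To the other terms we apply \eqref{gauge}, and then replace $\tilde m_{j+1}$ by $l_{j+1}$. The functions $\dbar\tilde a_j$ vanish near the singular points and to infinite order on $\d S$. So Lemmas \ref{ward} and \ref{ext} show that the error in each term is $O(\lambda^{-c})$ times the power of $\eps$ in front of it. By Green's formula, the contribution of $U$ becomes
\begin{equation}\label{outpart}
\frac1{2\pi i}\oint\Big(\sum_j\frac{\eps^j}{j+1}\tilde a_jl_{j+1}+\mathsf c\Big)dz .
\end{equation}
Adding \eqref{inpart} and using \eqref{gauge} for $m^\inn$, we obtain the first assertion.

The only replacement without a factor $\eps$ was made in $\int_U\dbar\tilde a_{0,0}\;\tilde m_1\,dA$. Suppose that $F=\mathsf g$ on $\d S$. Then $\tilde a_{0,0}-\mathsf g$ vanishes to infinite order on $\d S$, and vanishes identically near the singular points. In $U$ we have $\dbar\tilde m_1=\K$ and $\tilde m_1=m_1-\lambda V'=O(z^{-2})$. Therefore
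\[\int_U\dbar\tilde a_{0,0}\;\tilde m_1\,dA=-\int_U(\tilde a_{0,0}-\mathsf g)\,\K\,dA=O(\eps^2).\]
The corresponding term in \eqref{outpart} is $\oint\mathsf g\,l_1dz$, which is zero by Cauchy's theorem. So this replacement costs only $O(\eps^2)$.
\end{proof}

We now compute the forms that will be needed. Put $T=\d^2R$. On a regular arc $d\eta=0$, so that
\begin{equation}\label{T}
T\,dz=-\rho\,d\bar z .
\end{equation}

\begin{lem}\label{forms}
\begin{itemize}
\item[(a)] $\omega_0[F]=F\,(l_1-\frac12J)\,dz-\frac12\dbar F\,d\bar z$.
\item[(b)] If $\mathsf g$ is holomorphic near a regular arc, then $\omega_1[\mathsf g]=-\frac16\mathsf g\,\d\kappa\,dz$.
\item[(c)] $\omega_1[R]=\frac12l_1dz-\frac16J\,dz-\frac1{24}d\log T$.
\item[(d)] For $F\in\mathcal F$, the form $\omega_1[F]-\frac1{2\rho}\dbar F\;l_2\,dz$ is holomorphic in $\zeta$ near $\Sigma$.
\item[(e)] For real functions $H_0$ which vanish on the regular arcs, $\im\frac1{2\pi i}\omega_1[H_0]=d\Theta$. Here $\Theta$ is a linear differential expression in $H_0\circ\psi$, whose coefficients are meromorphic near $\d D$.
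\end{itemize}
\end{lem}

\begin{proof}
Let a prime denote $d/dz$ along the arc. Since $\dbar\d\eta=J\rho$, we have $\d\eta=T+J\eta+O(\eta^2)$, where $T$ and $J$ are continued holomorphically from the arc. Thus $\d^3R=T'+JT$ on the arc. From $\sum\tilde m_j^\inn s^j/j!=e^{\lambda(R^\sharp-R)}\mu^\inn$ we get, on the arc,
\begin{gather*}
\tilde m_1^\inn=\tfrac12J+\tfrac\eps6\d\kappa+O(\eps^2),\qquad\tilde m_2^\inn=\lambda T+O(1),\\
\tilde m_3^\inn=\lambda(T'+\tfrac52JT)+O(1),\qquad\tilde m_4^\inn=3\lambda^2T^2+O(\lambda).
\end{gather*}
Also $\calB=\rho\,\tilde a_{1,0}+O(\eps)$. Together with \eqref{T}, this gives (a). Part (b) follows by taking $\tilde a_0=\mathsf g$ and all other $\tilde a_j=0$.

(c) Write $R=c_2\eta^2+c_3\eta^3+\cdots$ with holomorphic coefficients. The equation $\d R=\eta$ gives
\[c_2=\frac1{2T},\qquad c_2'+2c_2J+3c_3T=0 .\]
So $\tilde a_{0,0}=\tilde a_{1,0}=0$, $\tilde a_{2,0}=c_2$ and $\tilde a_{3,0}=c_3$. The terms of order $\eps$ in \eqref{rep2} give
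\[\tilde a_{0,1}=c_2T=\tfrac12,\qquad\tilde a_{1,1}=2c_2'+c_2J+3c_3T=c_2'-c_2J.\]
At order $\eps$, the terms $j=0,1,2,3$ of the sum in \eqref{om} are, respectively,
\[\frac{l_1}2-\frac J4,\qquad\frac{T'}{4T}+\frac J4,\qquad-\frac{T'}{6T}-\frac{5J}{12},\qquad-\frac{T'}{8T}+\frac J4 .\]
The terms $j=1,2,3$ of $\calB$ at order $\eps$ are $\rho(c_2'-c_2J)$, $\rho(c_2J-c_2')$ and $c_3T\rho-c_3T\rho$, and they add up to zero. This proves (c).

(d) The form $\omega$ is the form in \eqref{outpart} minus the form in \eqref{inpart}, and the latter is holomorphic in $\zeta$. The coefficient of $\eps$ in $\mathsf c$ is a polynomial in $V',V'',V'''$ with holomorphic coefficients, and $\tilde a_{0,1}$ is such a polynomial in $V',V''$. These functions are holomorphic in $\zeta$, since $q\ge5$, and so is the form $l_1dz$. The only remaining term is $\frac12\tilde a_{1,0}l_2dz$.

(e) Suppose first that $H_0$ is supported near a compact part of a regular arc. Apply Proposition \ref{trace} with $\mathsf g=0$, and let $\lambda\to\infty$ with $x$ fixed, so that $\omega_0$ and $\omega_1$ do not change. Both area integrals are real. Hence $\frac1{2\pi i}\oint\omega_0[H_0]$ and $\frac1{2\pi i}\oint\omega_1[H_0]$ are real.

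Now $\im\frac1{2\pi i}\omega_1[H_0]$ is a linear differential expression in finitely many normal derivatives of $H_0\circ\psi$ on $\d D$, and these can be prescribed freely. Integration by parts writes it as $d\Theta$ plus an expression of order zero in these normal derivatives. The latter has integral zero for all compactly supported data, so it vanishes identically.
\end{proof}

\subsection{Proof of Theorem \ref{fl}}
The theorem is the case $t=0$ of the next proposition.

\begin{prop}\label{key}
Let $h$ be real and smooth on $\Omega$, and equal to $Q-\sum M_\nu\ell_\nu$ near $\d S$. Unless $t=0$, assume that $h$ vanishes near the $b_\nu$. Then
\[\int h\K\,dA=\lambda\int h\,d\sigma+\frac12\int_S\log\rho\;\Delta h\,dA+\eps\Big[\fa(S)+\frac16\int_S\kappa(\Delta h-\rho)\,dA\Big]+O(\lambda^{-1-c}).\]
\end{prop}

\begin{proof}
\emph{Step 1: completing $h$ to a complex function.} Put $\check h=\check Q-\sum M_\nu\ell_\nu$. Then
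\[\d\check h(z)=\sum_\nu\int_{O_\nu}\Big(\frac1{z-u}-\frac1{z-b_\nu}\Big)d\sigma(u).\]
A closed path which avoids the interior of $S$ has constant winding number on each $O_\nu$. So $\d\check h\,dz$ has zero integral along every such path. Hence there is a bounded holomorphic function $\mathsf g$ on $U$ with $\re\mathsf g=\check h$, which is continuous on $\bar U$, also at the double points.

At a singular point $p$, the two branches of $\mathsf g$ satisfy $\mathsf g_+-\mathsf g_-=2\int_p^z(\xi_+-\xi_-)$. This is divisible by $\xi_+-\xi_-$, so $\mathsf g_\pm=\alpha+\beta\xi_\pm$ with $\alpha,\beta$ holomorphic near $p$. At a cusp,
\[\beta=\frac{4(z-p)}{q+2}+O(|z-p|^2).\]
Choose a real $H\in\mathcal F$, supported near $\d S$, which equals $\im\mathsf g$ on $\d S$ and equals $\im(\alpha+\beta\xi)$ near each singular point. Put $F=h+iH$.

Then $F=\mathsf g$ on $\d S$, so Proposition \ref{trace} applies with error $O(\lambda^{-1-c})$. We take real parts in it. Near the regular arcs,
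\begin{equation}\label{split}
F=\mathsf g+R+iH_0,
\end{equation}
where $H_0=H-\im\mathsf g$ is real and vanishes on $\d S$.

\emph{Step 2: the area terms.} On $\d S$ we have
\[\d F\,dz+\dbar F\,d\bar z=\mathsf g'dz=2\d h\,dz=(\d F+\overline{\dbar F})\,dz,\]
so the form $\dbar F\,d\bar z$ is real. By Green's formula, every smooth real $u$ then satisfies
\begin{equation}\label{green}
\re\Big[\int_SF\Delta u\,dA-\frac1{2\pi i}\oint\mathsf g\,\d u\,dz\Big]=\int_Su\,\Delta h\,dA .
\end{equation}
Use \eqref{m1}, Lemma \ref{forms}(a), the identity $\oint\mathsf g\,l_1dz=0$, and \eqref{green} with $u=\log\rho$. The real part of the term of order one is then $\frac12\int_S\log\rho\;\Delta h\,dA$, as claimed.

\emph{Step 3: the poles.} Near a cusp, $F-\alpha-\beta\xi$ vanishes on both arcs, so it is divisible by $Y$. Thus $\dbar F/\rho=\beta+O(|z-p|^{q/2})$ on $\d S$. By Lemma \ref{forms}(d) and \eqref{l2}, the form $\omega_1[F]$ is regular at the double points, and at a cusp
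\[\omega_1[F]=\frac1{8(q+2)}\,\frac{dz}{z-p}+\text{a form holomorphic in }\zeta .\]
The indentation goes once around the tip in the positive direction. Therefore
\[\frac1{2\pi i}\oint\omega_1[F]=\frac1{2\pi i}\,\mathrm{p.v.}\!\int_{\d S}\omega_1[F]+\sum_p\frac1{8(q_p+2)},\]
where the principal value is taken symmetrically in $\zeta$.

\emph{Step 4: the principal value.} Insert \eqref{split}. The forms $\omega_1[\mathsf g]$ and $\omega_1[R]$ are integrable, by Lemma \ref{forms}(b),(c) and \eqref{T}. By Lemma \ref{forms}(e), the real part of the contribution of $iH_0$ comes from the boundary values of $\Theta$ at the ends of the omitted arcs. Since $H_0\circ\psi$ is real-analytic near $\Sigma$, the function $\Theta$ is meromorphic there. If the omitted arcs have half-length $\delta$, this contribution is thus an odd Laurent series in $\delta$. It converges as $\delta\to0$, so its limit is $0$.

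By \eqref{green} with $u=\kappa$, the form $\omega_1[\mathsf g]$ and the term of order $\eps$ in $\int_SF\K^\inn dA$ together contribute $\frac16\int_S\kappa\,\Delta h\,dA$.

It remains to integrate $\omega_1[R]$. We have $\oint l_1dz=0$ and $\frac1{2\pi i}\oint J\,dz=\int_S\kappa\rho\,dA$. By \eqref{T}, $T=-\rho e^{-2i\vartheta}$, where $\vartheta$ is the tangent angle of $\d S$. The tangent turns by $\pi$ at each cusp, so the total turning along the regular arcs is $2\pi\chi(S)-\pi\cdot\#\{\text{cusps}\}$. Hence
\[\re\frac1{2\pi i}\oint\omega_1[R]=-\frac16\int_S\kappa\rho\,dA+\frac{\chi(S)}{12}-\frac{\#\{\text{cusps}\}}{24}.\]
Finally $\frac1{24}-\frac1{8(q+2)}=\frac{q-1}{24(q+2)}$, so the constants add up to \eqref{anom}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s5}

\subsection{Flattening near the charges}
We first reduce to the case where $Q-\rho_\nu|z-b_\nu|^2$ is harmonic near each $b_\nu$, with $\rho_\nu=\rho(b_\nu)$. Using cutoffs at a small scale, replace $Q$ near each $b_\nu$ by its Taylor polynomial of degree two. This gives a potential $Q+v$, with $v$ supported in the interior of $S$, such that $\rho_u=\Delta(Q+uv)>0$ for $0\le u\le1$.

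The potentials $Q+uv$ all have the same droplet and the same masses $M_\nu$. Along this family, Lemma \ref{int} and \eqref{m1} give
\[\frac d{du}\log Z_n=-n\int v\,\K\,dA=-n^2\frac{dI}{du}-\frac n2\frac{dE}{du}-\frac16\int v\,\Delta\kappa_u\,dA+O(1/n),\]
where $I$ and $E$ denote the energy and the negative entropy. So the theorem for $Q+v$ implies the theorem for $Q$. From now on we assume that $Q$ has been flattened in this way.

\subsection{The density near a charge}
Suppose that $Q$ is flat in $|z-b_\nu|<2r_0$. For $|z-b_\nu|\le r_0/2$ and $X=\lambda\rho_\nu|z-b_\nu|^2$, we claim that
\begin{equation}\label{loc}
\K(z)=\lambda\rho_\nu\,e^{-X}\sum_{k\ge0}\frac{X^{k+t_\nu}}{\Gamma(k+t_\nu+1)}+O(e^{-c\lambda}).
\end{equation}
Indeed, after removal of a holomorphic factor, the weight in the disc is radial. The Bergman kernel of the disc gives the upper bound. For the lower bound, take the normalized monomials of degree $k\le\lambda\rho_\nu r_0^2$, cut them off near $|z-b_\nu|=\frac32r_0$, and correct them by Lemma \ref{basic}(c). The resulting elements of $\calP$ are orthonormal up to $O(e^{-c\lambda})$. The monomials of higher degree contribute $O(e^{-c\lambda})$ at $z$.

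The main term in \eqref{loc} is $\lambda\rho_\nu P(X)$, where $P$ is the distribution function of a Gamma variable with parameter $t=t_\nu$. Consequently
\begin{equation}\label{mom}
\int_0^\infty\big(1,\ X,\ \log X\big)\,(1-P(X))\,dX=\Big(t,\ \frac{t(t+1)}2,\ t\frac{\Gamma'}\Gamma(1+t)-t\Big).
\end{equation}

\subsection{An interpolating free energy}
Let $Z(\lambda,t)$ be the Gram determinant of $1,z,\ldots,z^{N-1}$, that is, the partition function divided by $N!$. With $G$ the Barnes function, put
\begin{align*}
\Phi(\lambda,t)={}&\sum_\nu\Big[\lambda t_\nu Q(b_\nu)+\frac{t_\nu(t_\nu+1)}2\log(\lambda\rho_\nu)-\log G(1+t_\nu)\Big]\\
&-\sum_{\mu<\nu}t_\mu t_\nu\ell_\mu(b_\nu),
\end{align*}
and $W=\log Z-\Phi$.

A unit charge at $b_\nu$ is the same as a particle fixed there. In the ensemble with $t_\nu=0$, therefore,
\[\K(b_\nu)=e^{-\phi(b_\nu)}\,\frac{Z|_{t_\nu=1}}{Z|_{t_\nu=0}} .\]
By \eqref{loc}, and since $G(1)=G(2)=1$, we get
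\begin{equation}\label{jump}
W|_{t_\nu=1}-W|_{t_\nu=0}=O(e^{-c\lambda}).
\end{equation}

Next we differentiate in a direction $(\dot\lambda,\dot t)$ with $\dot\lambda=\sum\dot t_\nu$, which keeps $N$ fixed. The derivative of $\log Z$ is $-\int h\K\,dA$, where $h=\dot\lambda Q-\sum\dot t_\nu\ell_\nu$. Let $\tau_\nu$ be a radial cutoff, equal to $1$ near $b_\nu$ and supported in $|z-b_\nu|<r_0/2$. By \eqref{loc} and \eqref{mom}, up to $O(e^{-c\lambda})$,
\begin{align*}
\int\tau_\nu h\,(\K-\lambda\rho)\,dA={}&-t_\nu\Big[\dot\lambda Q(b_\nu)-\sum_{\mu\ne\nu}\dot t_\mu\ell_\mu(b_\nu)\Big]-\dot\lambda\,\frac{t_\nu(t_\nu+1)}{2\lambda}\\
&+\dot t_\nu t_\nu\Big[\frac{\Gamma'}\Gamma(1+t_\nu)-1-\log(\lambda\rho_\nu)\Big].
\end{align*}
Recall that $\frac d{dt}\log G(1+t)=\frac12\log2\pi-\frac12-t+t\frac{\Gamma'}\Gamma(1+t)$. Hence $\dot\Phi$ plus the sum of these integrals equals
\[\sum_\nu\dot t_\nu\Big[\lambda Q(b_\nu)+\frac12\log\frac{\lambda\rho_\nu}{2\pi}+\frac12\Big].\]
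On $S$ we have $Q(z)-\int\log|z-w|^2d\sigma(w)=2I_Q[\sigma]-\int Q\,d\sigma$. It follows that $\int h\,d\sigma+\sum\dot t_\nu Q(b_\nu)=2\dot\lambda I_Q[\sigma]$. With $h^\circ=(1-\sum\tau_\nu)h$, we arrive at
\begin{equation}\label{Wdot}
\begin{split}
\dot W={}&-2\lambda\dot\lambda\,I_Q[\sigma]-\frac{\dot\lambda}2\Big(\log\frac\lambda{2\pi}+1\Big)-\frac12\sum_\nu\dot t_\nu\log\rho_\nu\\
&-\Big(\int h^\circ\K\,dA-\lambda\int h^\circ d\sigma\Big)+O(e^{-c\lambda}).
\end{split}
\end{equation}

\subsection{Integration in $\lambda$}
Fix $x\in(\R/\Z)^m$ with $\sum x_\nu=0$. Let $t_\nu$ be the fractional part of $\lambda M_\nu-x_\nu$. Then $N$ is an integer for every $\lambda$, and we write $W(\lambda,x)$ for the corresponding value of $W$. There are boundedly many jumps in each unit interval of $\lambda$, and by \eqref{jump} they are exponentially small.

Between the jumps we use \eqref{Wdot} with $\dot\lambda=1$ and $\dot t_\nu=M_\nu$, and we apply Proposition \ref{key} to $h^\circ$. On the support of $\tau_\nu$ we have $\rho=\rho_\nu$ and $\kappa=0$. Moreover, $\Delta h=\rho-\sum M_\nu\delta_{b_\nu}$. Thus
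\[\int_S\log\rho\;\Delta h^\circ dA=E_Q[\sigma]-\sum_\nu M_\nu\log\rho_\nu,\qquad\int_S\kappa(\Delta h^\circ-\rho)\,dA=0 .\]
Consequently, uniformly in $x$,
\[\d_\lambda W=-2\lambda I_Q[\sigma]-\frac12\Big(\log\frac\lambda{2\pi}+1\Big)-\frac{E_Q[\sigma]}2-\frac{\fa(S)}\lambda+O(\lambda^{-1-c}).\]
The error is integrable at infinity. So there is a function $\calG_0(x)$ such that
\begin{equation}\label{W}
W(\lambda,x)=-\lambda^2I_Q[\sigma]-\frac\lambda2\log\frac\lambda{2\pi}-\frac\lambda2E_Q[\sigma]-\fa(S)\log\lambda+\calG_0(x)+O(\lambda^{-c}),
\end{equation}
uniformly in $x$.

\subsection{The bounded term}
Now use \eqref{Wdot} with $\dot\lambda=0$ and $\dot t=-\dot x$, together with the first part of Proposition \ref{trace} and Lemma \ref{forms}(a). Integrate along a segment and let $\lambda\to\infty$. We find that $\calG_0$ is continuously differentiable, with
\begin{equation}\label{dG}
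d\calG_0(\dot x)=\sum_\nu\dot x_\nu\Big[k_\nu-\frac1{2\pi i}\oint\ell_\nu\,l_1\,dz\Big],
\end{equation}
where the constants $k_\nu$ do not depend on $x$.

Suppose that $O_\mu$ and $O_\nu$ lie in the same connected component of $S$. Along a closed line in the direction $\dot x=e_\mu-e_\nu$, the multipliers of $E$ do not change, and hence neither does $l_1$. By \eqref{dG}, $\calG_0$ is affine on this line. Being periodic, it is constant there. Thus $\calG_0$ depends only on the sums of the $x_\nu$ over $S^0,\ldots,S^g$. These sums add up to zero, so $\calG_0$ is a function on $(\R/\Z)^g$.

Finally, take $\lambda=n$ and $x_\nu=nM_\nu$. Then $t=0$ and $\Phi=0$, so
\[\log Z_n=\log n!+W(n,x)+O(e^{-cn}).\]
Theorem \ref{main} follows from \eqref{W} and Stirling's formula, with $\calG=\calG_0+\frac12\log2\pi$. \qed

\end{document}
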